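\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lin}[1]{\langle #1\rangle}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{reptheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\title{Frozen extensions of chirotopes and the Cordovil--Las Vergnas conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every realizable uniform chirotope of rank $4$ has a finite uniform extension in which no sequence of mutations can change any of the original signs. As a consequence, for $n$ large enough and $4\le r\le n-4$, the mutation graph of uniform oriented matroids of rank $r$ on $n$ elements is disconnected. This disproves a conjecture of Cordovil and Las Vergnas in every rank not covered by Ringel's homotopy theorem.
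\end{abstract}

\maketitle

\section{Introduction}

A \defn{uniform chirotope} of rank $r$ on a finite set $E$ is an alternating map $\chi$ from the $r$-tuples of distinct elements of $E$ to $\{-,+\}$ that satisfies the three-term Grassmann--Pl\"ucker relations. That is, for all distinct $e_1,\dots,e_{r-2},p,q,s,t\in E$, writing $[pq]$ for $\chi(e_1,\dots,e_{r-2},p,q)$,
\begin{equation}\label{eq:GP}
\text{the signs}\quad [pq][st],\quad -[ps][qt],\quad [pt][qs]\quad\text{are not all equal.}
\end{equation}
A \defn{uniform oriented matroid} is a pair $\{\chi,-\chi\}$, see~\cite[Sections~3.5 and~3.6]{BLSWZ}, and its \defn{bases} are the $r$-element subsets of $E$. The chirotope is \defn{realizable} if it records the signs of the determinants of a family of vectors of $\R^r$.

\bigskip

Two uniform chirotopes on $E$ differ by a \defn{mutation} if they disagree on exactly one basis. In an arrangement of pseudohyperplanes, a mutation is the flip of a simplicial cell. The \defn{mutation graph} $G_{r,n}$ has the uniform oriented matroids of rank $r$ on $\{1,\dots,n\}$ as vertices and the mutations as edges. We call a basis of $\chi$ \defn{frozen} if it has the same sign in all chirotopes that can be reached from $\chi$ by sequences of mutations. An \defn{extension} of $\chi$ is a chirotope of the same rank, on a larger set, that restricts to $\chi$. Our main result says that an extension can freeze everything we started with.

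\begin{theorem}\label{t:freeze}
Every realizable uniform chirotope $\chi$ of rank $4$ has a finite uniform extension $\widehat\chi$ in which all bases of $\chi$ are frozen.
\end{theorem}

\noindent
A realizable chirotope has no frozen basis, so $\widehat\chi$ cannot be made realizable by mutations. In other words, there are simple arrangements of pseudoplanes that no sequence of flips turns into a stretchable arrangement.

\bigskip

Cordovil and Las Vergnas conjectured that every mutation graph is connected, see~\cite{RS} and~\cite[Section~7.3]{BLSWZ}. Theorem~\ref{t:freeze} refutes this.

\begin{theorem}\label{t:CLV}
There is an integer $n_0$ such that for all $n\ge n_0$ and $4\le r\le n-4$, some connected component of $G_{r,n}$ contains no realizable oriented matroid. In particular, $G_{r,n}$ is disconnected, and so is its quotient by relabelings and reorientations. For fixed $r\ge4$, the number of components of $G_{r,n}$ tends to infinity with $n$.
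\end{theorem}

\noindent
The range of $r$ is optimal: the conjecture holds in rank at most $3$ by Ringel's homotopy theorem~\cite{Ringel,RS}, and in corank at most $3$ by duality. Our proof gives no reasonable bound on $n_0$.

\subsection{Proof overview}

The statement of Theorem~\ref{t:freeze} is modeled on a result of Goaoc and Padrol~\cite{GP}, who pin down a point configuration by a finite generic extension. They first add a degenerate structure of points and lines, and then perturb it into general position in a way that retains the constraints. They also confine a point by placing controlled points on both sides of it in a pencil of hyperplanes. Our construction resembles these two steps, but resisting mutations requires a different degenerate structure and a non-realizable perturbation.

\medskip

Our elements are the edges of a graph whose vertices are generic points of $\R^4$, each edge being represented by its direction. Triangles of the graph give collinear triples, and $4$-cliques give complete quadrilaterals, the figures from which Von Staudt constructions are assembled. In Section~\ref{s:marked} we show that the collinear triples can be perturbed in independently chosen directions, subject to one sign condition per $4$-clique.

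\medskip

A Grassmann--Pl\"ucker relation can prevent a basis from flipping as long as four other bases keep their signs. We look for a finite set of bases that all protect one another in this way. Section~\ref{s:criterion} reduces this to the following problem: certain $4$-cliques, called tasks, must each be equipped with a small gadget, called a guard, and each guard creates new tasks. In Section~\ref{s:guards} we construct guards so that, after two rounds, the new tasks return to a fixed compact set. Finitely many types of tasks therefore suffice, and a theorem of Hodkinson and Otto closes the process up into a finite graph (Section~\ref{s:closing}). The two theorems are deduced in Section~\ref{s:proofs}.

\subsection{Context, motivation, and related work}

\subsubsection*{Mutation graphs.}
Roudneff and Sturmfels~\cite{RS} proved that the realizable oriented matroids induce a connected subgraph of $G_{r,n}$. Knauer and Marc~\cite{KM} compared the labeled and unlabeled versions of the conjecture and verified it for $n\le9$. Richter-Gebert~\cite{RG}, and later Bokowski and Rohlfs~\cite{BR}, found uniform oriented matroids of rank $4$ with an element that takes part in no mutation. That property concerns a single step, whereas a frozen basis resists sequences of any length. We know of no earlier counterexample to the conjecture. We do not address the related question of Las Vergnas of whether every uniform oriented matroid admits at least one mutation.

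\subsubsection*{Disconnected spaces of extensions and tilings.}
Disconnectedness was known when part of the structure is fixed by assumption. Mn\"ev and Richter-Gebert~\cite{MRG} constructed oriented matroids with disconnected extension spaces, and Santos~\cite{Santos} constructed a point set with a disconnected graph of triangulations. The work closest to ours is that of Liu~\cite{Liu1,Liu2}, who found vector configurations in $\R^3$ with disconnected flip graphs of zonotopal tilings and with disconnected spaces of liftings. These liftings have rank $4$, but the bases containing one distinguished element are not allowed to change. Two of our ingredients come from this line of work: the use of a family of signs that protect one another, and Liu's use of complete quadrilaterals in which three perturbed triples block the fourth. The new difficulty is that no sign is fixed by assumption, so every sign used in the argument needs its own protection.

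\subsubsection*{Rigidity from extensions.}
In~\cite{GP}, a finite generic extension forces all realizations of a configuration to be close to a prescribed one, up to affine maps. Theorem~\ref{t:freeze} is a combinatorial counterpart, in which the set of realizations is replaced by a component of the mutation graph. The theorems of~\cite{GP} are not used in our proofs.

\section{Terminology and preliminaries}

We write $\lin{\cdot}$ for the linear span and $\Sp$ for the unit sphere of $\R^5$. The volume of the parallelepiped spanned by $x_1,\dots,x_k$ is denoted $\vol(x_1,\dots,x_k)$. It equals $\vol(x_1,\dots,x_{k-1})\cdot\dist(x_k,\lin{x_1,\dots,x_{k-1}})$.

\bigskip

Let $T$ be a triple of independent vectors of $\R^5$. The \defn{pencil} of $T$ is the projective line associated with the plane $\R^5/\lin T\cong\lin T^\perp$. Measuring angles makes it a circle of length $\pi$. Every $x\notin\lin T$ defines a point of the pencil, and the distance $\angle_T(x,y)$ between two such points is the angle between the hyperplanes $\lin{T,x}$ and $\lin{T,y}$. If all vectors are in $\Sp$, then
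\begin{equation}\label{eq:angle}
\angle_T(x,y)\ \ge\ \sin\angle_T(x,y)\ \ge\ \dist(y,\lin{T,x})\ \ge\ \vol(T,x,y).
\end{equation}
Given four distinct points of a projective line, $q$ and $t$ \defn{separate} $p$ from $s$ if $p$ and $s$ lie in different arcs between $q$ and $t$. In terms of vectors, this means that $\det(p,q)\det(q,s)\det(s,t)\det(t,p)<0$.

\bigskip

Now let $\chi$ be a uniform chirotope of rank $4$, let $e,e',p,q,s,t$ be distinct elements, and write $[pq]=\chi(e,e',p,q)$. If $[pq][qs][st][tp]=-$, we say that the basis $\{e,e',p,s\}$ is \defn{held} by the four bases
\[\{e,e',p,q\},\quad\{e,e',q,s\},\quad\{e,e',s,t\},\quad\{e,e',t,p\}.\]

\begin{lemma}\label{l:held}
Let $\Sigma$ be a set of bases of $\chi$. Suppose that every member of $\Sigma$ is held by four bases, each of which is frozen or belongs to $\Sigma$. Then every member of $\Sigma$ is frozen.
\end{lemma}
\begin{proof}
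Otherwise, consider a sequence of mutations and its first step that flips a member $\{e,e',p,s\}$ of $\Sigma$. Just before and just after this step, the four bases that hold it have their original signs, so $[pq][st]=[pt][qs]$. By~\eqref{eq:GP}, the product $[ps][qt]$ equals this common sign at both moments. This is impossible, since the step changes $[ps]$ and not $[qt]$.
\end{proof}

\section{Tools: Marked graphs and their chirotopes}\label{s:marked}

We call the $3$-cliques of a graph \defn{triangles} and its $4$-cliques \defn{tetrahedra}. A \defn{marked graph} is a finite simple graph together with a vector $x_u\in\R^5$ for every vertex $u$ and a vector $c_{ijk}\in\R^5$ for every ordered triangle, alternating in $i,j,k$. We require that the vectors of any clique with at most four vertices be independent, and that $c_{ijk}\notin\lin{x_i,x_j,x_k}$. We often write $u$ for $x_u$.

To a triangle $T=\{i,j,k\}$ we associate the linear form
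\[h_T=\det(x_i,x_j,x_k,c_{ijk},\,\cdot\,),\]
which does not depend on the order of $i,j,k$. It vanishes at exactly one point of the pencil of $T$, namely the point defined by $c_{ijk}$. We call that point the \defn{mark} of $T$. Every nonzero form vanishing on $\lin T$ is a positive multiple of $h_T$ for a unique choice of $c_{ijk}\in\Sp\cap\lin T^\perp$. We make this choice whenever we specify a triangle by its form.

The \defn{sign} of a face $T$ in a tetrahedron $T\cup\{z\}$ is the sign of $h_T(z)$, and its \defn{clearance} is the distance from $z$ to the mark in the pencil of $T$. A tetrahedron is \defn{coherent} if it has a positive face and a negative face. A marked graph is coherent if all its tetrahedra are. In a tetrahedron $\{a,i,j,k\}$, the signs of the faces are the signs of
\begin{equation}\label{eq:faces}
-\det(x_a,x_i,x_j,x_k,c)\qquad\text{for}\quad c=c_{aij},\ c_{ajk},\ c_{aki},\ c_{ikj}.
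\end{equation}
Note that the four oriented cycles $aij$, $ajk$, $aki$, $ikj$ add up to zero.

\bigskip

Let $\Gamma$ be a coherent marked graph that is \defn{generic}, meaning that the coordinates of the $x_u$ and of the $c_{ijk}$ (one order per triangle) are algebraically independent. We assume that $\Gamma$ has at least six edges, and we define a chirotope on them.

Rescale each $x_u$ so that its last coordinate is $1$. This leaves the pencils unchanged and, by~\eqref{eq:faces}, multiplies the four signs of any tetrahedron by a common sign. Identify $\R^4$ with the vectors of last coordinate $0$. For an oriented edge $uv$ put $p_{uv}=x_v-x_u\in\R^4$. To every oriented cycle $C$ of length $3$ or $4$ we assign a vector $d_C\in\R^4$, which changes sign with the orientation.
\begin{itemize}
\item For a triangle $ijk$, let $d_{ijk}\in\R^4$ be congruent to $c_{ijk}$ modulo $\lin{i,j,k}$.
\item For every set $K$ of four vertices, let $n_K\in\R^4$ be a unit normal to the differences of its points. Choose real numbers $\gamma^K_{uv}=-\gamma^K_{vu}$ on the edges inside $K$ such that their sum $\gamma^K(C)$ along $C$ has the sign of $n_K\cdot d_C$ for every triangle $C$ in $K$, and is nonzero for every $4$-cycle $C$ in $K$. For such a $4$-cycle put $d_C=\gamma^K(C)\,n_K$.
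\end{itemize}
The numbers $\gamma^K$ exist. Indeed, if $K$ is not a tetrahedron, its triangles are linearly independent cycles. If it is, they satisfy only the relation noted after~\eqref{eq:faces}, and coherence says that the prescribed signs are compatible with this relation. A small perturbation then takes care of the $4$-cycles.

Consider four distinct oriented edges $e_1,\dots,e_4$. If they form a forest, we put
\[\chi_\Gamma(e_1,\dots,e_4)=\sign\det(p_{e_1},\dots,p_{e_4}),\]
which is nonzero by genericity. Otherwise they contain exactly one cycle $C$. Perturb each $p_e$ to $p_e+\varepsilon q_e$, where $q_{vu}=-q_{uv}$, and let $q(C)$ be the sum of the $q_e$ along $C$. By a column operation, the perturbed determinant is
\begin{equation}\label{eq:firstorder}
\pm\,\varepsilon\det\bigl(q(C),p_{e},p_{e'},p_{e''}\bigr)+O(\varepsilon^2),
\end{equation}
where $e,e',e''$ are the edges left after deleting one edge of $C$. We define $\chi_\Gamma(e_1,\dots,e_4)$ as the sign of this determinant for $q(C)=d_C$ and small $\varepsilon>0$. The leading term is nonzero, by genericity if $C$ is a triangle and by the choice of $\gamma^K$ otherwise. If the four edges lie inside a set $K$ of four vertices, then the leading term depends only on $n_K\cdot q(C)$.

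Reversing an edge changes the sign of $\chi_\Gamma$, and does not affect which bases hold which. We fix an arbitrary orientation of each edge.

\begin{lemma}\label{l:chirotope}
The map $\chi_\Gamma$ is a uniform chirotope of rank $4$ on the edges of $\Gamma$.
\end{lemma}
\begin{proof}
Each relation~\eqref{eq:GP} involves six edges. It therefore suffices to find, for every set $F$ of six edges, vectors $q_e$ such that $(p_e+\varepsilon q_e)_{e\in F}$ realizes the restriction of $\chi_\Gamma$ for small $\varepsilon>0$.

If the cycles of length at most $4$ in $F$ are linearly independent, we can achieve $q(C)=d_C$ for all of them. Otherwise two cycles share an edge, so $F$ contains three internally disjoint paths with the same ends. Their lengths are $(1,2,2)$, $(2,2,2)$ or $(1,2,3)$. In the last case $F$ has only two short cycles, and they are independent. This leaves three cases.
\begin{itemize}
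\item $F$ is the edge set of a tetrahedron $K$. Take $q_e=\gamma^K_e\,n_K$.
\item $F$ consists of two triangles on a set $K$ of four vertices, and one edge not inside $K$. For each of the two triangles $C$, let $q(C)$ be the positive multiple of $d_C$ with $n_K\cdot q(C)=\gamma^K(C)$. This equation then also holds for the $4$-cycle.
\item $F$ is a complete bipartite graph $K_{2,3}$. Its cycles $C_1,C_2,C_3$ have length $4$, add up to zero when suitably oriented, and have pairwise non-parallel normals $n_1,n_2,n_3$. Only the signs of $n_i\cdot q(C_i)$ matter. Start with $q(C_i)=d_{C_i}$ for $i=1,2$, and add to $q(C_1)$ a vector orthogonal to $n_1$ that gives $n_3\cdot q(C_3)$ the required sign.\qedhere
\end{itemize}
\end{proof}

Let $T=\{v,a,y\}$ be a triangle and let $s,s'\notin T$ be distinct neighbors of $v$. By definition,
\[\chi_\Gamma(va,vy,vs,vs')=\sign\det(p_{va},p_{vy},p_{vs},p_{vs'}),\qquad
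\chi_\Gamma(va,vy,ay,vs)=\sign\det(p_{va},p_{vy},d_{vay},p_{vs}).\]
Since $\R^4/\lin{p_{va},p_{vy}}\cong\R^5/\lin T$, we obtain the following rule.
\begin{quote}
(P)\quad For bases that contain $va$ and $vy$, the condition for being held is separation in the pencil of $T$, where an edge $vs$ stands for the point $s$ and the edge $ay$ stands for the mark.
\end{quote}

\section{A criterion for frozen bases}\label{s:criterion}

All definitions in this section make sense in any marked graph, and are stable under small perturbations of its vectors. The lemmas refer to the chirotope $\chi_\Gamma$ of a generic coherent marked graph.

\bigskip

A \defn{task} is an ordered tetrahedron $(v,a,y,z)$ whose faces $vay$ and $vaz$ have the same nonzero sign. The \defn{basis of the task} is $\{va,vy,ay,vz\}$.

A \defn{cap} with \defn{apex} $a$ is a tetrahedron $\{a,i,j,k\}$ in which the three faces containing $a$, called its \defn{sides}, have the same nonzero sign, and the \defn{bottom} $ijk$ has the opposite sign. The six \defn{tasks of the cap} are the tuples $(v,a,y,z)$ with $\{v,y,z\}=\{i,j,k\}$. Its three \defn{bottom bases} are the sets $\{ij,jk,ki,va\}$ with $v\in\{i,j,k\}$.

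\begin{lemma}\label{l:cap}
Each bottom basis of a cap is held by the other two bottom bases and the bases of two tasks of the cap.
\end{lemma}
\begin{proof}
Let $K=\{a,i,j,k\}$ be the cap and write $\gamma=\gamma^K$. Adding a coboundary to $\gamma$ does not change its sums along cycles, so we may assume that $\gamma_{ij}=\gamma_{ik}=0$. On the edges of $K$, the chirotope is realized by the vectors $p_e+\varepsilon\gamma_en_K$. Modulo $p_{ij}$ and $p_{ik}$, and in the basis $(p_{ia},\varepsilon n_K)$, the edges $jk$, $ja$, $ia$, $ka$ become
\[(0,\gamma_{jk}),\qquad(1,\gamma_{ja}),\qquad(1,\gamma_{ia}),\qquad(1,\gamma_{ka}).\]
The product of the four determinants of cyclically consecutive vectors is
\[-\gamma_{jk}^2\,(\gamma_{ja}-\gamma_{ia})(\gamma_{ia}-\gamma_{ka})=-\gamma(ijk)^2\,\gamma(aij)\,\gamma(aki).\]
It is negative by~\eqref{eq:faces}, because the sides have equal signs. Hence $\{ij,ik,jk,ia\}$ is held by the other two bottom bases and by the bases of the tasks $(i,a,j,k)$ and $(i,a,k,j)$.
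\end{proof}

The next figure protects bases that are forests. A \defn{pinwheel} $(v,w;s_1,s_2,s_3,s_4)$ consists of an edge $vw$ and four common neighbors of $v$ and $w$, indexed modulo $4$, such that for every $i$,
\begin{center}
in the pencil of $vws_i$, the points $s_{i-1}$ and $s_{i+1}$ separate the mark from $s_{i+2}$.
\end{center}
Its four \defn{star bases} are $B_i=\{vw,vs_{i-1},vs_i,vs_{i+1}\}$, and its eight \defn{blade bases} are $\{vw,vs_i,ws_i,vs_{i\pm1}\}$. Rule~(P) for the triangle $vws_i$ gives the following.

\begin{lemma}\label{l:pinwheel}
The star basis $B_i$ is held by $B_{i-1}$, $B_{i+1}$ and two blade bases.\qed
\end{lemma}

Let $K=\{v,u,u',u''\}$ be a tetrahedron. A \defn{brace} on $K$ with \defn{center} $v$ and \defn{pivot} $u$ is a pair $(w,f)$ of vertices outside $K$, with $w$ adjacent to all of $K$ and $f$ adjacent to $v,w,u',u''$, such that
\begin{enumerate}[(B1)]
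\item $(v,w;u,u',f,u'')$ is a pinwheel,
\item $vwuu'$ is a cap with apex $u'$, and $vwuu''$ is a cap with apex $u''$,
\item $vwu'f$ and $vwu''f$ are caps with apex $w$.
\end{enumerate}
A \defn{guard} of a task $(v,a,y,z)$ consists of two braces $(w^-,f^-)$ and $(w^+,f^+)$ on $\{v,a,y,z\}$, both with center $v$, such that
\begin{enumerate}[(G1)]
\item in the pencil of $vay$, the points $w^-$ and $w^+$ separate $z$ from the mark,
\item for each $w\in\{w^-,w^+\}$, the tetrahedron $vayw$ is a cap with apex $w$ or $y$.
\end{enumerate}
The \defn{caps of the guard} are those in (B2), (B3) and (G2), and the tasks \defn{created} by the guard are the tasks of these caps. A set $\cT$ of tasks is \defn{closed} if every member of $\cT$ has a guard that creates only members of $\cT$.

\begin{proposition}\label{p:criterion}
The basis of every task in a closed set is frozen in $\chi_\Gamma$.
\end{proposition}
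\begin{proof}
Choose a guard as in the definition for each task of the closed set $\cT$. Let $\Sigma$ consist of the bases of the tasks in $\cT$, the bottom bases of the caps of these guards, and the star bases of their pinwheels. By Lemma~\ref{l:held}, it suffices to show that each member of $\Sigma$ is held by members of $\Sigma$.

For bottom bases, this is Lemma~\ref{l:cap}.

For star bases, by Lemma~\ref{l:pinwheel}, we need the blade bases of each brace to be in $\Sigma$. The two that contain the triangle $vwu$ are bottom bases of the caps in (B2). The other six are the bases of the tasks $(v,u',w,u)$, $(v,w,u',f)$, $(v,w,f,u')$, and of their analogues with $u''$ in place of $u'$. These are tasks of the caps in (B2) and (B3).

Finally, consider a task $(v,a,y,z)\in\cT$. By (G1) and (P), its basis is held by the bases $\{va,vy,vz,vw\}$ and $\{va,vy,ay,vw\}$ for $w\in\{w^-,w^+\}$. The first is a star basis. By (G2), the second is either a bottom basis of the cap $vayw$ or the basis of its task $(v,y,a,w)$.
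\end{proof}

\section{Construction of guards with uniform bounds}\label{s:guards}

We now construct guards by adding vertices to a marked graph. The main point is to keep the created tasks from becoming more and more degenerate. Throughout this section, all vectors of marked graphs lie in $\Sp$.

\subsection{Constants}

Let $\eta>0$ be small. If $L$ and $M$ are subspaces of $\R^5$ with $\dim M<\dim L$, then some unit vector of $L$ is orthogonal to $M$. Hence the points of $\Sp\cap L$ within distance $\eta$ of $M$ make up a fraction $O(\eta)$ of $\Sp\cap L$. We take $\eta<1/100$ so small that this fraction is always less than $1/16$.

\begin{lemma}\label{l:lune}
There is $\eta'\in(0,\eta)$ with the following property. For all $v,a,y,z\in\Sp$ with $\vol(v,y,z)\ge\eta^2$, there is a unit vector $w_0=\mu_vv+\mu_yy+\mu_zz$, with $\mu_y$ and $\mu_z$ of any prescribed nonzero signs, whose distance to each of $\lin v,\lin a,\lin y,\lin z$ exceeds $\eta$ and whose distance to the span of any two of $v,a,y,z$ exceeds $\eta'$.
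\end{lemma}
\begin{proof}
The signs select a lune of the $2$-sphere $\Sp\cap\lin{v,y,z}$, with corners $\pm v$ and angle at least $\eta^2$. This lune is a union of half great circles. On each of them, the conditions involving $\eta$ exclude less than half of the middle third. So the area that remains is bounded below in terms of $\eta$ alone. The other conditions exclude an area $O(\eta')$.
\end{proof}

Put $\tau=\eta\eta'$, $\kappa=\eta\tau$ and $\alpha=\eta\eta'\kappa/2$. A task $(v,a,y,z)$ is \defn{fat} if
\begin{enumerate}[(F1)]
\item its edges have volume at least $\eta$, and each of its triangles $T=ijk$ satisfies $\vol(T)\ge\tau$ and $\dist(c_{ijk},\lin T)\ge1/2$,
\item $\vol(v,y,z)\ge\eta^2$ and $\vol(v,a,y,z)\ge\kappa$,
\item its faces $vay$ and $vaz$ have clearance at least $\alpha$.
\end{enumerate}
A task is described by eight unit vectors, four for its vertices and four for its faces. The data of the fat tasks, coherent or not, form a compact set $\cA\subset\Sp^8$.

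\subsection{Pinwheels and braces}

\begin{lemma}\label{l:makepinwheel}
Let $v,w,s_1,\dots,s_4\in\Sp$ be such that $v$, $w$ and any three of the $s_i$ are independent. Write $\lambda_1s_1+\lambda_3s_3\equiv\lambda_2s_2+\lambda_4s_4$ modulo $\lin{v,w}$, with all $\lambda_i\ne0$, and let $\rho\in\{-,+\}$. Then the triangles $vws_i$ can be marked so that the mark is the midpoint of the arc between $s_{i-1}$ and $s_{i+1}$ that avoids $s_{i+2}$, and
\[\sign h_{vws_i}(s_j)=\rho\,\sign(\lambda_i\lambda_j)\qquad\text{for all }i\ne j.\]
\end{lemma}
\begin{proof}
Put $e_i=\lambda_is_i$. Modulo $\lin{v,w,s_i}$ we have $e_{i+2}\equiv e_{i-1}+e_{i+1}$. So the points of the open arc in question are the zeros of the forms that are positive at $e_{i-1}$ and $e_{i+1}$, and such forms are also positive at $e_{i+2}$. Take one that vanishes at the midpoint and multiply it by $\rho\sign\lambda_i$.
\end{proof}

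Let $K=\{v,u,u',u''\}$ be a marked tetrahedron, and let $w,f\in\Sp$ with $w\notin\lin K$. For $k\in\{u,u',u''\}$, let $\varphi_k$ be the coefficient of $k$ when $f$ is expressed in the basis $K\cup\{w\}$, and put
\[\theta_k=\sign\bigl(\varphi_k\,h_{K\setminus k}(w)\bigr).\]
We add $w$ and $f$ as new vertices, with exactly the edges required in a brace. A clique is \defn{new} if it contains $w$ or $f$.

\begin{lemma}\label{l:brace}
Suppose that $\vol(v,w,u',u'')>\eta'\kappa$, that $f$ has distance more than $\eta$ from the three hyperplanes spanned by $v$, $w$ and two of $u,u',u''$, and that $\theta_{u'}=\theta_{u''}\ne0$.
\begin{enumerate}[(a)]
\item The new triangles can be marked so that $(w,f)$ is a brace with center $v$ and pivot $u$, all new tetrahedra are coherent, and all new sides of the four caps of the brace have clearance more than $\alpha$.
\item If moreover $\theta_u=\theta_{u'}$ and $\angle_{wuu''}(v,u')>\pi/5$, then we can in addition make $vwu'u''$ a cap with apex $w$ whose sides have clearance more than $\alpha$.
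\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta=\theta_{u'}$. Apply Lemma~\ref{l:makepinwheel} with
\[(s_1,\dots,s_4)=(u,u',f,u''),\qquad(\lambda_1,\dots,\lambda_4)=(-\varphi_u,\varphi_{u'},1,\varphi_{u''}),\qquad\rho=-\theta\sign(\varphi_u\varphi_{u'}\varphi_{u''}),\]
and then reverse the sign of $h_{vwu}$. This gives (B1), together with the following signs.
\begin{itemize}
\item In $vwuu'$, the face $vwu'$ and the old face $vuu'$ both have sign $\theta\sign\varphi_{u''}$, and $vwu$ has the opposite sign. The same holds with $u'$ and $u''$ exchanged.
\item In each of $vwu'f$ and $vwu''f$, the two faces containing $vw$ have the same sign.
\item In $vwu'u''$, the two faces containing $vw$ have sign $-\theta\sign\varphi_u$, and the old face $vu'u''$ has sign $\theta_u\sign\varphi_u$.
\end{itemize}
By~\eqref{eq:angle}, the marks of $vwu'$ and $vwu''$ are midpoints of arcs longer than $\eta$, and the mark of $vwf$ is the midpoint of an arc of length at least $\vol(v,w,u',u'',f)>2\alpha$. These arcs contain no $s_j$ in their interior. So these three triangles have clearance more than $\alpha$ in every tetrahedron that contains them.

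\medskip

Each of the triangles $wuu'$, $wuu''$, $wu'f$, $wu''f$, $vu'f$, $vu''f$ is a face of exactly one of the tetrahedra in (B2) and (B3). Give it clearance $\pi/2$ there, and the sign that this cap requires. Now (B2) and (B3) hold. Moving the marks slightly, we may assume that the new triangles marked so far have nonzero signs in all tetrahedra.

The remaining new triangles are $wu'u''$ and $u'u''f$, and the remaining new tetrahedra are
\[vwu'u'',\qquad uwu'u'',\qquad vu'u''f,\qquad wu'u''f.\]
The vectors $v$ and $u$ are independent modulo $\lin{w,u',u''}$, so we can prescribe the signs of $h_{wu'u''}$ at both. We do so to make the first two tetrahedra coherent. Likewise $v$ and $w$ are independent modulo $\lin{u',u'',f}$, and we choose $h_{u'u''f}$ to make the last two coherent. This proves~(a).

\medskip

For (b), we treat $wu'u''$ and $wuu''$ differently. Since $\theta_u=\theta$, we can make $vwu'u''$ a cap with apex $w$ by choosing the sign of $wu'u''$. We do this with clearance close to $\pi/2$ and with $h_{wu'u''}(u)\neq0$. Next, the points $v$ and $u'$ cut the pencil of $wuu''$ into two arcs longer than $\pi/5$. Placing the mark at the midpoint of one or the other, we can prescribe the signs of $h_{wuu''}$ at both $v$ and $u'$, with clearance more than $\pi/10$. We keep the sign at $v$, and choose the sign at $u'$ to make $uwu'u''$ coherent.
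\end{proof}

We will place $w$ close to the hyperplane $\lin K$, where the signs $\theta_k$ are easy to compute. Let $n$ be a unit normal to $\lin K$. Suppose that, up to a positive factor,
\[w=\sum_{k\in K}\mu_k\,k+\varepsilon n\quad\text{with }\varepsilon>0,\qquad\text{and that}\qquad f=\sum_{k\in K}f_k\,k+f_nn\quad\text{with }f_n<-\eta.\]
Then
\begin{equation}\label{eq:theta}
\theta_k=\sign\Bigl(\bigl(f_k-\mu_kf_n/\varepsilon\bigr)\bigl(\mu_kh_{K\setminus k}(k)+\varepsilon h_{K\setminus k}(n)\bigr)\Bigr).
\end{equation}
As $f$ is a unit vector, its coefficients are bounded in terms of $K$. We conclude:
\begin{quote}
(S)\quad If $\mu_k\ne0$ is fixed and the face $K\setminus k$ has a nonzero sign in $K$, then $\theta_k$ equals this sign for all small $\varepsilon$, uniformly in $f$.
\end{quote}

\subsection{Two kinds of guards}

Suppose that a guard is obtained by adding four vertices, with only the edges that its braces require. We call it \defn{clean} if all new tetrahedra are coherent, all new edges and triangles satisfy the inequalities of (F1) strictly, and all sides of its caps have clearance more than $\alpha$.

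The first construction accepts any fat task, but may produce very flat caps.

\begin{lemma}\label{l:first}
Every fat task can be given a clean guard.
\end{lemma}
\begin{proof}
Let $(v,a,y,z)$ be the task, $K$ its tetrahedron, and $\sigma$ the common sign of $vay$ and $vaz$. In the pencil of $vyz$, choose a point at distance at least $\pi/4$ from both $a$ and the mark, and represent it by a vector $t=\beta a+n$. Take $w_0$ from Lemma~\ref{l:lune}, and let $w$ be the unit vector in the direction of $w_0+\varepsilon t$, for small $\varepsilon>0$. The distance conditions of that lemma imply $|\mu_v|,|\mu_y|,|\mu_z|>\eta'$.

In the pencils of the three old faces through $v$, the point $w$ lies as follows.
\begin{itemize}
\item For $vyz$, it is the point $t$, at distance at least $\pi/4$ from the mark.
\item For $vaz$, it is $\mu_yy+\varepsilon n$. This point is close to $y$, on a side determined by the sign of $\mu_y$. Since $y$ has distance at least $\alpha$ from the mark, we can choose this sign so that $w$ has distance more than $\alpha$.
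\item For $vay$, it is $\mu_zz+\varepsilon n$. This point is close to $z$, on a side determined by the sign of $\mu_z$. The two choices of this sign give vectors $w^-$ and $w^+$ that satisfy (G1).
\end{itemize}

Let $w$ be either of them. The points $a$ and $t$ cut the pencil of $vyz$ into two arcs, given by $f_a/f_n<\beta$ and $f_a/f_n>\beta$. For $f_n<0$, Equation~\eqref{eq:theta} with $\mu_a=\varepsilon\beta$ gives
\[\theta_a=\sign\bigl((\beta-f_a/f_n)\,h_{vyz}(t)\bigr).\]
So $\theta_a=\sigma$ on one of the two arcs. That arc has length at least $\pi/4$, and hence corresponds to at least a quarter of $\Sp$. By the choice of $\eta$, we find in it a unit vector $f$ at distance more than $\eta$ from $\lin K$ and from the three hyperplanes of Lemma~\ref{l:brace}. Replacing $f$ by $-f$ if necessary, we have $f_n<-\eta$. By~(S), also $\theta_y=\theta_z=\sigma$.

\medskip

We apply Lemma~\ref{l:brace}(b) with $(u,u',u'')=(z,a,y)$, and check its remaining hypotheses. As $\varepsilon\to0$, the volume $\vol(v,w,a,y)$ tends to $|\mu_z|\vol(K)>\eta'\kappa$. The hyperplane $\lin{w,z,y,v}$ equals $\lin{v,y,z,t}$, while $\lin{w,z,y,a}$ tends to $\lin K$ because $\mu_v\ne0$. So $\angle_{wzy}(v,a)$ tends to $\angle_{vyz}(t,a)\ge\pi/4$.

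We obtain a brace in which $vayw$ is a cap with apex $w$, so (G2) holds. The old triangles that occur as sides of caps are $vaz$ and $vyz$, and their clearances were bounded above. The new edges and triangles containing $w$ but not $f$ have volumes more than $\eta$ and $\tau$ respectively, by Lemma~\ref{l:lune} and (F1). So do those containing $f$, because $\dist(f,\lin{v,w,a,y})>\eta$.
\end{proof}

The second construction restores fatness, at the cost of an arbitrarily small loss of clearance.

\begin{lemma}\label{l:second}
Every task that satisfies \textup{(F1)}, and satisfies \textup{(F3)} strictly, can be given a clean guard all of whose created tasks satisfy \textup{(F2)} strictly.
\end{lemma}
\begin{proof}
Let $(v,a,y,z)$ be the task and $K$ its tetrahedron. By the choice of $\eta$, there is a unit vector $w_0\in\lin K$ at distance more than $\eta$ from the spans of the four faces of $K$. In particular, all its coefficients are nonzero. Let $w^\pm$ be the unit vector in the direction of $\pm w_0+\varepsilon n$, for small $\varepsilon>0$. In the pencil of $vay$ these two points are close to $z$ and on opposite sides of it, so (G1) holds.

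Let $w$ be either of them. Choose $f\in\Sp$ with $f_n<-\eta$ at distance more than $\eta$ from the three hyperplanes of Lemma~\ref{l:brace}. We have $\theta_y=\theta_z\ne0$ by~(S), and $\vol(v,w,y,z)>\eta\tau=\kappa$. Lemma~\ref{l:brace}(a) with $(u,u',u'')=(a,y,z)$ gives a brace in which $vayw$ is a cap with apex $y$. So (G2) holds.

The old triangles that occur as sides of caps are $vay$ and $vaz$. As $\varepsilon\to0$, their clearances tend to their clearances in $K$, which exceed $\alpha$. The distance conditions on $w$ and $f$ show that all new edges have volume more than $\eta$, that all new triangles have volume more than $\eta^2$, and that the four caps have volume more than $\eta\tau=\kappa$. Since the bottoms of these caps are new triangles, (F2) holds strictly.
\end{proof}

\section{Closing up the construction}\label{s:closing}

Applying Lemmas~\ref{l:first} and~\ref{l:second} alternately would produce an infinite graph. To obtain a finite one we use the following theorem. A \defn{partial isomorphism} of a relational structure is an isomorphism between two induced substructures. A \defn{Gaifman clique} is a set of elements any two distinct members of which occur together in a tuple of some relation.

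\begin{proposition}[Hodkinson and Otto~\cite{HO}]\label{p:HO}
Every finite structure $A$ in a finite relational language is an induced substructure of a finite structure $B$ such that
\begin{enumerate}[(i)]
\item every partial isomorphism of $A$ extends to an automorphism of $B$, and
\item every Gaifman clique of $B$ is mapped into $A$ by some automorphism of $B$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{p:closing}
Let $\Gamma_0$ be a coherent marked graph with unit vectors, in which each $c_{ijk}$ is orthogonal to $\lin{i,j,k}$. Let $\cT_0$ be a set of tasks of $\Gamma_0$. Then some finite coherent marked graph containing $\Gamma_0$ has a closed set of tasks containing $\cT_0$.
\end{proposition}
\begin{proof}
Choose $\eta$ so small that all tasks of $\cT_0$ are fat. This is possible because $\tau,\kappa,\alpha<\eta$.

Start from a single fat task, the \defn{root}. Give it a guard by Lemma~\ref{l:first}, and give each task created by that guard a guard by Lemma~\ref{l:second}. The tasks created in the second round, the \defn{leaves}, are fat. Each brace is attached along a tetrahedron, so there are no tetrahedra besides the root and those examined in Lemma~\ref{l:brace}. We call a marked graph of this shape a \defn{template} if it has these guards, its leaves are fat, and its tetrahedra other than the root are coherent.

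\medskip

In the templates just constructed, every required inequality that involves a vector outside the root is strict. So each point of $\cA$ has a neighborhood in $\cA$, a choice of the other vectors, and a number $\delta>0$, such that we still have a template when the root moves in that neighborhood and each other vector moves by at most $\delta$. Finitely many of these neighborhoods cover the compact set $\cA$. Let $\delta$ be the least of the corresponding numbers, and let $X=-X$ be a finite $\delta$-dense subset of $\Sp$ that contains the vectors of $\Gamma_0$. Then every fat task with data in $X$ is the root of a template with data in $X$. Distinct vertices are allowed to carry equal vectors.

Let $A$ be the disjoint union of $\Gamma_0$ and one such template for each coherent fat task with data in $X$. It is a finite coherent marked graph. We regard it as a relational structure with the edge relation and, for each $\xi\in X$, the unary relation $x_u=\xi$ and the ternary relation $c_{ijk}=\xi$. Let $B$ be given by Proposition~\ref{p:HO}.

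By (ii), every vertex of $B$, every tuple of a relation of $B$, and every clique of its edge relation is carried into $A$ by an automorphism. Hence $B$ is a simple graph in which each vertex and each ordered triangle has exactly one vector, and these vectors make it a coherent marked graph.

\medskip

Consider the tasks of $\cT_0$, the roots of the templates, and the tasks created in the templates. Let $\cT$ be the set of their images under all automorphisms of $B$. A root, or a task created in a first round, has a guard in its template that creates only members of $\cT$. A leaf or a member of $\cT_0$ is a coherent fat task with data in $X$, so it is isomorphic to a root. By~(i), it is the image of that root under an automorphism of $B$. Since automorphisms preserve $\cT$ and send guards to guards, $\cT$ is closed.
\end{proof}

\section{Proof of Theorems~\ref{t:freeze} and~\ref{t:CLV}}\label{s:proofs}

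It remains to express the signs of a given configuration through finitely many tasks.

\setcounter{reptheorem}{0}
\begin{reptheorem}
Every realizable uniform chirotope $\chi$ of rank $4$ has a finite uniform extension $\widehat\chi$ in which all bases of $\chi$ are frozen.
\end{reptheorem}
\begin{proof}
Let the vectors $b_s\in\R^4$, $s\in E$, realize $\chi$. Take the complete graph on $E\cup\{v\}$, with $x_v=(0,1)$ and $x_s=(b_s,1)$. Put $c_{ijk}=q_{ij}+q_{jk}+q_{ki}$ for generic vectors $q_{ij}=-q_{ji}\in\R^5$. In every tetrahedron the four numbers~\eqref{eq:faces} are nonzero and add up to zero, so this marked graph is coherent.

For every basis $S=\{s_1,s_2,s_3,s_4\}$ of $\chi$, add two vertices $w_S^-$ and $w_S^+$, each adjacent exactly to $S\cup\{v\}$. Give them generic vectors that separate $s_3$ from $s_4$ in the pencil of $vs_1s_2$. Let $w$ be either of them. Mark the triangles $vws_i$ by Lemma~\ref{l:makepinwheel}. Then $(v,w;s_1,s_2,s_3,s_4)$ is a pinwheel, and $(v,w,s_i,s_j)$ is a task for all $i\ne j$. By genericity, the signs of $h_{ws_is_j}$ can be prescribed at $v$ and at any one other vertex of $S$. We use the sign at $v$ to make $vws_is_j$ coherent. For $j=i+1$, we also use the sign at $s_{i+2}$ to make $ws_is_{i+1}s_{i+2}$ coherent.

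After normalizing the vectors, we have a coherent marked graph $\Gamma_0$ as in Proposition~\ref{p:closing}. Let $\cT_0$ be the set of all the tasks $(v,w,s_i,s_j)$. Apply that proposition, and perturb the vectors of the resulting graph slightly to make it generic. Coherence, tasks, guards and separations are preserved. Call the result $\Gamma$, and put $\widehat\chi=\chi_\Gamma$. By Lemma~\ref{l:chirotope}, this is a uniform chirotope. Its restriction to the edges $vs$, $s\in E$, is $\chi$, because these edges form a forest and $p_{vs}$ is close to $b_s$.

\medskip

By Proposition~\ref{p:criterion}, the bases of the tasks in $\cT_0$ are frozen. They include all blade bases of the pinwheels of $\Gamma_0$. By Lemmas~\ref{l:pinwheel} and~\ref{l:held}, the star bases of these pinwheels are frozen too. Finally, by~(P), the basis $\{vs_1,vs_2,vs_3,vs_4\}$ is held by the four star bases $\{vs_1,vs_2,vs_j,vw_S^\pm\}$ with $j\in\{3,4\}$. So it is frozen by Lemma~\ref{l:held}.
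\end{proof}

We conclude with the consequence for mutation graphs.

\setcounter{reptheorem}{1}
\begin{reptheorem}
There is an integer $n_0$ such that for all $n\ge n_0$ and $4\le r\le n-4$, some connected component of $G_{r,n}$ contains no realizable oriented matroid. In particular, $G_{r,n}$ is disconnected, and so is its quotient by relabelings and reorientations. For fixed $r\ge4$, the number of components of $G_{r,n}$ tends to infinity with $n$.
\end{reptheorem}
\begin{proof}
A realizable uniform chirotope of rank $r\ge2$ has no frozen basis. Indeed, move one vector of the basis to its negative, along a path that crosses the hyperplanes spanned by the other vectors one at a time. Each crossing is a mutation, and the basis ends with the opposite sign. A path in $G_{r,n}$ lifts to a sequence of mutations of chirotopes, and a frozen basis remains frozen along such a sequence. So the component of an oriented matroid with a frozen basis contains no realizable one.

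\medskip

Theorem~\ref{t:freeze} provides a uniform chirotope of rank $4$ with a frozen basis, say on $m$ elements. Every uniform chirotope $\chi$ has a uniform single-element extension, for instance a lexicographic one~\cite[Section~7.2]{BLSWZ}. By duality it also has a uniform coextension, that is, a uniform chirotope $\chi'$ of rank one higher, with one new element $e$, such that $\chi'(e,\cdot)=\chi$. A mutation of an extension or of a coextension changes $\chi$ by at most one mutation. Hence a frozen basis $B$ stays frozen in an extension, and $B\cup\{e\}$ is frozen in a coextension.

We thus obtain a chirotope with a frozen basis whenever $r\ge4$ and $n-r\ge m-4$. For $n\ge n_0=2m$, this covers all $4\le r\le n/2$. Duality preserves mutations and realizability, and covers $n/2\le r\le n-4$. Relabelings and reorientations are automorphisms of $G_{r,n}$ that preserve realizability, so paths in the quotient lift to $G_{r,n}$ and the quotient is disconnected as well.

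\medskip

Finally, fix $r\ge4$ and $N$. Take $N$ distinct realizable uniform oriented matroids of rank $4$ on a common set $E$, and apply Theorem~\ref{t:freeze} to each. Coextend the results by a common set $Z$ of $r-4$ elements, and then extend them to a common set of any sufficiently large size $n$. All bases $B\cup Z$ with $B\subseteq E$ are frozen, and their signs distinguish the $N$ oriented matroids. So these lie in $N$ different components of $G_{r,n}$.
\end{proof}

\end{document}
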